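\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\B{\mathbb B}
\def\F{\mathcal F}
\def\N{\mathcal N}
\def\E{\mathcal E}
\def\Rh{\mathcal R}
\def\hd{\dim_{\mathcal H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Necklaces, rhombuses and regular simplices]{On necklaces, rhombuses and regular simplices inside thin subsets of $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greenleaf, Iosevich and Pramanik showed that a compact set $E\subset\R^d$ with $\hd(E)>\frac{d+3}{2}$ contains $k$-necklaces of constant gap, for even $k$ and an interval of gaps. We lower the threshold to $\frac{d+1}{2}+\frac1{k-2}$ for all $d\ge2$. In odd dimensions we find a rhombus as soon as $\hd(E)>\frac{d+1}{2}$, which is sharp in $\R^3$. We also treat odd $k$. In particular, for every $k\ge3$ the critical dimension for $k$-necklaces, and even for regular simplices with $k$ vertices, is $(\frac12+o(1))d$ as $d\to\infty$. No regularity or Fourier decay is assumed.
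\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A set of positive Lebesgue measure contains every finite pattern up to similarity. For a Lebesgue null set of large Hausdorff dimension, much depends on the pattern. Mattila and Sj\"olin \cite{MS99} proved that the distance set of a compact set $E\subset\R^d$ contains an interval if $\hd(E)>\frac{d+1}{2}$. Bennett, Iosevich and Taylor \cite{BIT16} extended this to open chains with equal links. This paper is about closed chains.

\begin{definition}
Let $k\ge3$. A \emph{$k$-necklace} in $E$ with gaps $\vec t=(t_1,\dots,t_k)\in(0,\infty)^k$ is a sequence $x^1,\dots,x^k\in E$ with $|x^i-x^{i+1}|=t_i$, where $x^{k+1}=x^1$. It is \emph{non-degenerate} if its points are distinct, and it has \emph{constant gap} $t$ if every $t_i=t$. A \emph{rhombus} is a non-degenerate $4$-necklace of constant gap. It need not be planar.
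\end{definition}

Two constructions limit what can be true. Part (b) below is a special case of M\'ath\'e's theorem on rational polynomials of degree two.

\begin{theorem}[Maga \cite{Mag10}, M\'ath\'e \cite{Mat17}]\label{negative}\
\begin{enumerate}[(a)]
\item There is a compact set of dimension $2$ in $\R^2$ with no equilateral triangle, and one with no parallelogram.
\item There is a compact set of dimension $\frac d2$ in $\R^d$ in which no three distinct points satisfy $|x-y|=|x-z|$.
\end{enumerate}
\end{theorem}

Our starting point is the following positive result.

\begin{theorem}[Greenleaf, Iosevich and Pramanik \cite{GIP17}]\label{gip}
Let $d\ge4$, let $k$ be even, and let $E\subset\R^d$ be compact with $\hd(E)>\frac{d+3}{2}$. Then $E$ contains a non-degenerate $k$-necklace of constant gap $t$ for all $t$ in some open interval.
\end{theorem}

The same paper finds rhombuses for $d\ge3$ under a Fourier decay hypothesis. Iosevich, Magyar, A.~McDonald and B.~McDonald \cite{IMMM25} removed that hypothesis in $\R^3$ when $\hd(E)>2.887\ldots$. Following work of Iosevich and Liu \cite{IL19} on equilateral triangles, Iosevich and Magyar \cite{IM23} found simplices and many other distance graphs, including odd necklaces for $d\ge3$. Their thresholds are very close to $d$ and are not explicit. For Ahlfors--David regular sets and even $k$, the threshold $\frac{d+1}{2}$ is stated in the preprint \cite{McD26}; see Remark \ref{regular}. The recent proof of Falconer's conjecture \cite{OAI26,BIY26} gives a set of distances of positive measure when $\hd(E)>\frac d2$, but it does not address intervals or loops.

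\section{Statement of Results}

Our first result improves Theorem \ref{gip} and extends it to $d=2,3$ and to odd $k$.

\begin{theorem}\label{necklace}
Let $d\ge2$ and $k\ge3$, and let $E\subset\R^d$ be compact. Suppose that one of the following holds.
\begin{enumerate}[(i)]
\item $k$ is even and $\displaystyle \hd(E)>\frac{d+1}{2}+\frac1{k-2}$.
\item $k$ is odd, $(d,k)\ne(2,3),(3,3)$, and $\hd(E)>d-\epsilon(d,k)$, where $\epsilon(d,k)>0$ is a suitable constant.
\item $\displaystyle \hd(E)>\frac d2+C\,(kd^2\log d)^{2/5}$, where $C$ is a suitable absolute constant.
\end{enumerate}
Then there is a non-empty open interval $I$ such that $E$ contains a non-degenerate $k$-necklace of constant gap $t$ for every $t\in I$. In cases (i) and (ii), every $\vec t\in I^k$ is the gap vector of a non-degenerate necklace in $E$. In case (iii), the necklace may be chosen with \emph{all} of its mutual distances equal to $t$.
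\end{theorem}

For rhombuses, part (i) gives the threshold $\frac{d+2}{2}$. If we ask only for existence, we can gain another $\frac12$ in odd dimensions.

\begin{theorem}\label{rhombus}
Let $d\ge3$ be odd. Every compact set $E\subset\R^d$ with $\hd(E)>\frac{d+1}{2}$ contains a rhombus.
\end{theorem}

Let $\mathfrak s(d,k)$ be the least $s$ such that every compact $E\subset\R^d$ with $\hd(E)>s$ contains a non-degenerate $k$-necklace of constant gap.

\begin{corollary}\label{critical}
Let $d\ge2$ and $k\ge3$.
\begin{enumerate}[(a)]
\item $\mathfrak s(3,4)=2$.
\item $\mathfrak s(d,k)<d$ if and only if $(d,k)\ne(2,3),(2,4)$.
\item For each fixed $k$, $\mathfrak s(d,k)/d\to\frac12$ as $d\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds follow from Theorem \ref{negative}. For (a), note that a planar rhombus is a parallelogram, and place Maga's set in a plane of $\R^3$. The upper bounds are Theorems \ref{necklace} and \ref{rhombus}, except for $\mathfrak s(3,3)<3$, which is proved in \cite{IM23}.
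\end{proof}

\begin{remark}\label{regular}
We do not use \cite{McD26}. Its passage from $\epsilon$-approximate to exact configurations assumes only that the vertices are $3\epsilon$-separated, and this does not keep them distinct in the limit. For instance, $[0,\frac12]\times\{0,1\}$ contains such approximate $4$-necklaces of gap $1$ for all small $\epsilon$, but no rhombus of side $1$.
\end{remark}

\begin{remark}
The exponent in part (i) matches the one obtained over finite fields by Iosevich, Jardine and B.~McDonald \cite{IJM21}. Cycle densities are related to Schatten norms, in an abstract setting, in \cite{KLS22}. Part (ii) follows \cite{IL19,IM23} in comparing a measure of nearly full dimension with a bounded function. Two ideas come from the study of angles in \cite{HKK13}: Ramsey's argument, used in part (iii), and slicing by orthogonal subspaces, used for Theorem \ref{rhombus}. The latter also recalls Lenz's unit distance construction.
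\end{remark}

\section{Proof of Theorem \ref{necklace}}

\subsection{Preliminary calculations}

Balls are closed unless stated otherwise, $\B=B(0,1)$, and $|\mu|$ is the total mass of $\mu$. We write $\widehat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}d\mu(x)$ and $I_a(\mu)=\iint|x-y|^{-a}d\mu\,d\mu$. For $0<s\le d$, let $\F(s)$ be the set of probability measures on $\B$ with $\mu(B(x,r))\le2r^s$ for all $x,r$. It is weakly compact and shrinks as $s$ increases.

Given $s$, a \emph{piece of radius $r_0$} is a non-zero finite measure $\alpha$, together with a ball $B(x_0,r_0)$ carrying it, such that
\[
\alpha(B(x,r))\le2|\alpha|(r/r_0)^s\quad\text{for all }x,r.
\]
Translating, dilating and dividing by $|\alpha|$ turns a piece into an element of $\F(s)$, its \emph{normalization}. The next lemma iterates an observation in \cite{IM23}, credited there to Petridis.

\begin{lemma}\label{pieces}
Let $\mu$ be a finite measure with $\mu(B(x,r))\le Cr^s$ for all $x,r$, and let $\eta>0$. Then $\mu$ is a finite or countable sum of pieces of radius at most $\eta$.
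\end{lemma}

\begin{proof}
Let $\mu'\neq0$ be the restriction of $\mu$ to a Borel subset of a ball of radius $\eta$. The number $S=\sup r^{-s}\mu'(B(x,r))$ is positive and finite, and it is unchanged if we require $r\le\eta$. Choose a ball $B$ of radius $r_0\le\eta$ with $\mu'(B)\ge Sr_0^s/2$. Then $\mu'|_B$ is a piece. Thus every set of positive measure has a subset on which $\mu$ restricts to a piece of radius at most $\eta$. A maximal disjoint family of such subsets is countable and carries $\mu$.
\end{proof}

Our theorems are invariant under similarities. By Frostman's lemma and Lemma \ref{pieces}, we may therefore assume that $E$ supports a measure in $\F(s)$, for any chosen $s<\hd(E)$.

\begin{lemma}[see \cite{GIP17}]\label{energy}
If $\mu\in\F(s)$ and $d-s<a<d$, then
\[
\int|\widehat{f\mu}(\xi)|^2|\xi|^{-a}d\xi\le C(d,s,a)\|f\|_{L^2(\mu)}^2 .
\]
\end{lemma}

\begin{proof}
The left side is a multiple of $\iint|x-y|^{a-d}f(x)\overline{f(y)}\,d\mu\,d\mu$. Since $d-a<s$, we have $\sup_x\int|x-y|^{a-d}d\mu(y)\le C$, and Schur's test applies.
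\end{proof}

For a compact operator $X$, let $\|X\|_p$ be the $\ell^p$ norm of its singular values, and let $S_p$ be the corresponding Schatten class. We use H\"older's inequality and interpolation for these norms, the bound $|\tr X|\le\|X\|_1$, and the density of finite rank operators; see \cite{Sim05}.

\subsection{Upper bound}

Let $\sigma_t$ be the uniform probability measure on the sphere of radius $t$. Fix a smooth radial $\rho\ge0$ supported in $\B$ with integral $1$. Put $\rho_j(x)=2^{jd}\rho(2^jx)$ and $\sigma_t^j=\sigma_t*\rho_j$. For $\mu\in\F(s)$, let $T_t^j$ be the self-adjoint operator on $L^2(\mu)$ with kernel $\sigma_t^j(x-y)$. Approximate necklaces are counted by
\begin{equation}\label{count}
\N_k^j(\mu,\vec t)=\int\prod_{i=1}^k\sigma^j_{t_i}(x^i-x^{i+1})\,d\mu(x^1)\cdots d\mu(x^k)=\tr\big(T^j_{t_1}\cdots T^j_{t_k}\big).
\end{equation}
Until the end of \S\ref{oddsection} we assume that
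\begin{equation}\label{range}
\frac{d+1}{2}+\frac1{k-2}<s\le d .
\end{equation}

\begin{lemma}\label{schatten}
The operators $T_t^j$ converge in $S_k$ to an operator $T_t$. Moreover, $\N_k^j(\mu,\vec t)$ converges to $\N_k(\mu,\vec t):=\tr(T_{t_1}\cdots T_{t_k})$, which is continuous on $\F(s)\times(0,\infty)^k$.
\end{lemma}

\begin{proof}
All constants below are uniform for $\mu\in\F(s)$ and $t$ in a compact subset of $(0,\infty)$. Choose $\gamma$ with $\frac1{k-2}<\gamma<\min\{2,s-\frac{d+1}{2}\}$. Since $\rho$ is radial,
\[
|\widehat{\rho_{j+1}}(\xi)-\widehat{\rho_j}(\xi)|\le C\min\{1,|2^{-j}\xi|^2\}\le C|2^{-j}\xi|^\gamma .
\]
Also $|\widehat{\sigma_t}(\xi)|\le C|\xi|^{-\frac{d-1}{2}}$. Apply Plancherel, Cauchy--Schwarz and Lemma \ref{energy}, first with $a=\frac{d-1}{2}$ and then with $a=\frac{d-1}{2}-\gamma$. This gives the operator norm bounds
\[
\|T_t^j\|_\infty\le C,\qquad \|T_t^{j+1}-T_t^j\|_\infty\le C2^{-j\gamma}.
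\]
Since $0\le\sigma_t^j\le C2^j$, the Hilbert--Schmidt norm satisfies
\[
\|T_t^j\|_2^2=\iint\sigma_t^j(x-y)^2d\mu\,d\mu\le C2^j\langle T_t^j1,1\rangle\le C2^j .
\]
Now $\|X\|_k^k\le\|X\|_2^2\|X\|_\infty^{k-2}$ yields $\|T_t^0\|_k\le C$ and
\[
\|T_t^{j+1}-T_t^j\|_k^k\le C2^{j(1-(k-2)\gamma)} .
\]
The exponent is negative, so $T_t^j$ converges geometrically in $S_k$. By H\"older's inequality, the continuous functions $\N_k^j$ converge locally uniformly to $\N_k$.
\end{proof}

\subsection{The non-degeneracy argument}

\begin{lemma}\label{nondegenerate}
If $\N_k(\mu,\vec t)>0$, then $\supp\mu$ contains a non-degenerate $k$-necklace with gaps $\vec t$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a weak limit point of the measures integrated in \eqref{count}. It has mass $\N_k(\mu,\vec t)$ and is carried by necklaces in $\supp\mu$ with gaps $\vec t$. For continuous functions $f_i$, viewed as multiplication operators, Lemma \ref{schatten} gives
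\[
\int\prod_{i=1}^k f_i(x^i)\,d\Lambda=\tr(f_1T_{t_1}\cdots f_kT_{t_k}).
\]
After a cyclic relabeling, it suffices to show that $\Lambda\{x^1=x^{l+1}\}=0$ for $1\le l<k$. Put $p=k/l\in(1,\infty)$. Then $X=T_{t_1}\cdots T_{t_l}\in S_p$ and $Y=T_{t_{l+1}}\cdots T_{t_k}\in S_{p'}$.

Take finitely many continuous $\phi_n\ge0$, with supports of diameter at most $\eta$, such that $\sum\phi_n^2=1$ on $\B$. Define $P_\eta Z=\sum\phi_nZ\phi_n$. Then
\[
\Lambda\{x^1=x^{l+1}\}\le\sum_n\int\phi_n(x^1)\phi_n(x^{l+1})\,d\Lambda=\tr\big((P_\eta X)Y\big)\le\|P_\eta X\|_p\|Y\|_{p'} .
\]
We claim that $\|P_\eta X\|_p\to0$ as $\eta\to0$. The inequality $\sum\|\phi_nf\|\,\|\phi_ng\|\le\|f\|\,\|g\|$ in $L^2(\mu)$ shows that $P_\eta$ is a contraction on $S_\infty$ and on $S_1$, hence on $S_p$. So it is enough to consider a rank one operator $Z$, with kernel $f(x)g(y)$. The kernel of $P_\eta Z$ is bounded by $|f(x)g(y)|1_{|x-y|\le\eta}$, and $\mu$ has no atoms. Therefore $\|P_\eta Z\|_\infty\le\|P_\eta Z\|_2\to0$. As $\|P_\eta Z\|_1$ stays bounded and $p>1$, the claim follows.
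\end{proof}

By Lemmas \ref{schatten} and \ref{nondegenerate}, parts (i) and (ii) follow once we find a single $t$ with $\N_k(\mu,(t,\dots,t))>0$.

\subsection{Proof of Theorem \ref{necklace} (i)}

Let $\mu\in\F(s)$ be supported on $E$, with $s$ as in \eqref{range}. Since $k$ is even and $T_t$ is self-adjoint,
\[
\tr T_t^k\ge\|T_t\|_\infty^k\ge\langle T_t1,1\rangle^k .
\]
Choose $r\in(0,1)$ with $m:=(\mu\times\mu)\{|x-y|\ge2r\}>0$. The measure $\int_r^3\sigma_t\,t^{d-1}dt$ is $c_d$ times Lebesgue measure on $\{r\le|x|\le3\}$. Hence $\int_r^3\langle T_t^j1,1\rangle t^{d-1}dt\ge c_dm$ whenever $2^{-j}\le r$. Letting $j\to\infty$, we find a $t$ with $\langle T_t1,1\rangle>0$. \qed

\subsection{Proof of Theorem \ref{necklace} (ii)}\label{oddsection}

The assumption on $(d,k)$ lets us fix $s<d$ satisfying \eqref{range}. If the assertion fails, there are $s_n\to d$ and $\mu_n\in\F(s_n)\subset\F(s)$ with $\N_k(\mu_n,(t,\dots,t))=0$ for all $t$. A weak limit point $\mu$ lies in $\F(d)$, so $d\mu=h\,dx$ with $h$ bounded. By Lemma \ref{schatten}, $\N_k(\mu,(t,\dots,t))=0$ for all $t$.

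Translation is continuous in $L^k$, so $\int h(x)\prod_{i=1}^{k-1}h(x+y^i)\,dx\ge\frac12\int h^k$ when all the $y^i$ are small. Thus, for a small fixed $t$ and all large $j$,
\[
\N_k^j(\mu,(t,\dots,t))\ge\frac12\Big(\int h^k\Big)\,(\sigma_t^j)^{*k}(0).
\]
The map $(u^1,\dots,u^k)\mapsto\sum u^i$ on $(tS^{d-1})^k$ vanishes at the edge vectors of a regular planar $k$-gon. It is a submersion there, because those vectors are not all parallel. Hence $\sigma_t^{*k}\ge c\,dx$ near the origin for some $c>0$, and $(\sigma_t^j)^{*k}(0)\ge c$ for large $j$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{necklace} (iii)}

We slice $E$ repeatedly by spheres centered on $E$, with radii taken from a short list, until one radius has been used $k$ times. Many steps are needed, so we cannot afford constants that grow exponentially with $d$. The following form of the usual Plancherel bound has constant $1$.

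\begin{lemma}\label{mehler}
Let $\mu$ be a compactly supported measure on $\R^d$ such that
\[
\int e^{-\kappa^2|x-y|^2/2}d\mu(x)\le\kappa^{-s}\quad\text{for all }y\in\R^d,\ \kappa\ge1 ,
\]
and let $d\nu=e^{-|x|^2/2}d\mu$. For $\lambda\in\R$, the operator on $L^2(\nu)$ with kernel $e^{i\lambda x\cdot y}$ has norm at most $(1+\lambda^2)^{-(s-d/2)/2}$.
\end{lemma}

\begin{proof}
We may assume $\lambda>0$. Write $\lambda=\frac{2r}{1-r^2}$ with $0<r<1$, and put $\kappa=\frac{1+r^2}{1-r^2}=\sqrt{1+\lambda^2}$. Let $h_n$, for multi-indices $n$, be the normalized Hermite functions on $\R^d$. Mehler's formula (see \cite[Ch.~1]{Tha93}) states that for $|z|<1$,
\[
\sum_nz^{|n|}h_n(x)h_n(y)=\big(\pi(1-z^2)\big)^{-d/2}\exp\frac{4z\,x\cdot y-(1+z^2)(|x|^2+|y|^2)}{2(1-z^2)},
\]
with uniform convergence. Put $\psi_n(x)=(\pi(1+r^2))^{d/4}e^{|x|^2/2}h_n(\sqrt\kappa\,x)$. Taking $z=ir$ and $z=r$ gives
\begin{align*}
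\sum_n(ir)^{|n|}\psi_n(x)\psi_n(y)&=e^{i\lambda x\cdot y},\\
\sum_nr^{|n|}\psi_n(x)\psi_n(y)&=\kappa^{d/2}e^{\kappa\lambda x\cdot y-\lambda^2(|x|^2+|y|^2)/2}=:K(x,y).
\end{align*}
By Cauchy--Schwarz in $n$, the norm of the first kernel is at most that of $K$. Schur's test finishes the proof, since
\[
\int K(x,y)\,d\nu(y)=\kappa^{d/2}\int e^{-|\kappa y-\lambda x|^2/2}d\mu(y)\le\kappa^{d/2-s}.\qedhere
\]
\end{proof}

Let $C_0$ be a large absolute constant, and set
\[
a=C_0(kd^2\log d)^{2/5},\quad s_0=\tfrac d2+3a,\quad s_1=\tfrac d2+a,\quad b=\frac{40d}{a},\quad h=\frac{\sqrt a}{100d}.
\]
Assume that $\hd(E)>s_0$. This forces $a\le d/6$, so by increasing $C_0$ we may assume that $d$ exceeds any given absolute constant. Let $J=\lfloor4/h\rfloor$, and for $1\le j\le J$ fix an arbitrary $v_j\in[jh,\,jh+d^{-4}]$. For a measure $\mu$ on $\B$, define
\[
\Psi(\mu)=\sup_{y\in\R^d,\ \tau>0}\ \tau^{-s_1}\int e^{-s_0|x-y|^2/(2\tau^2)}d\mu(x).
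\]

\begin{lemma}\label{step}
Let $s_0-a\le s\le s_0$. Let $\mu$ be a measure on $\B$ with $\mu(B(y,r))\le r^s$ for all $y,r$, and with $\Psi(\mu)\ge e^{-s_0/2-a}$. Then there are $x\in\supp\mu$, an index $j$, and a measure $\mu'$ on $\{y\in\supp\mu:|x-y|^2=v_j\}$ such that
\[
\mu'(B(y,r))\le r^{s-b}\ \text{ for all }y,r,\qquad\Psi(\mu')\ge d^{-b-2}\Psi(\mu).
\]
\end{lemma}

\begin{proof}
\emph{The extremal Gaussian.} The layer cake formula and Stirling's formula give
\[
\int e^{-s_0|x-y|^2/(2\tau^2)}d\mu(x)\le\Gamma\big(1+\tfrac s2\big)\Big(\frac{2\tau^2}{s_0}\Big)^{s/2}\le d\,e^{-s/2}\tau^s .
\]
The integral is also at most $|\mu|\le1$. Hence $\Psi(\mu)$ is attained at some $(y_0,\tau)$, and we may take $y_0\in\B$. If $\tau\le1$, then $e^{-s_0/2-a}\le d\,e^{-s_0/2+a/2}\tau^a$. So $\tau\ge e^{-2}$ in all cases. Put
\[
g(y)=\frac{e^{-s_0|y-y_0|^2/(2\tau^2)}}{\tau^{s_1}\Psi(\mu)},\qquad\nu=g\mu .
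\]
Then $\nu$ is a probability measure. The denominator of $g$ is at most $1$, so $g\ge e^{-110d}$ on $\B$. Define
\[
U_\omega f(x)=\int e^{-2\pi i\omega|x-y|^2}f(y)\,d\mu(y).
\]
As a function of $\omega$, this is the Fourier transform of the image of $f\mu$ under $y\mapsto|x-y|^2$.

In the variable $\sqrt{s_0}\,(y-y_0)/\tau$, the measure $\mu/(\tau^{s_1}\Psi(\mu))$ satisfies the hypothesis of Lemma \ref{mehler} with exponent $s_1$, by maximality. Up to unimodular functions of one variable, the kernel of $U_\omega$ becomes the kernel in that lemma, with $\lambda=4\pi\omega\tau^2/s_0$. Since $|\lambda|\ge|\omega|/(5d)$,
\begin{equation}\label{decay}
\int|U_\omega f|\,d\nu\le\Big(1+\frac{\omega^2}{25d^2}\Big)^{-a/2}\|f/g\|_{L^2(\nu)} .
\end{equation}

\emph{Choice of $x$.} For $l\ge0$, let $r_l=(1+1/d)^{-l}$ and $\Omega_l=(d/r_l)^b\ge d^3$. Let $\mathcal B_l$ consist of the open balls of radius $(1+2/d)r_l$ centered at the points of a maximal $r_l/d$-separated subset of $B(0,2)$. There are at most $(5d/r_l)^d$ of them. We choose $x\in\supp\mu$ such that
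\begin{gather}
\sum_{n\ne0}|U_{n/h}g(x)|\le\frac12,\qquad\int2\pi|\omega|\,|U_\omega g(x)|\,d\omega\le d^3,\label{good1}\\
\int_{|\omega|>\Omega_l}|U_\omega1_B(x)|\,d\omega\le(r_l/d)^d\quad\text{for all }l\ge0,\ B\in\mathcal B_l.\label{good2}
\end{gather}
Such a point exists by Markov's inequality. Indeed, by \eqref{decay} the $\nu$-means of the two quantities in \eqref{good1} are at most $\sum_{n\ne0}(200n^2)^{-1}<\frac1{50}$ and $d^2$. For $|\omega|\ge d^3$, the decay factor in \eqref{decay} is at most $|\omega|^{-a/2}$. So the mean of the left side of \eqref{good2} is at most $e^{110d}\Omega_l^{-a/4}\le(r_l/d)^{9d}$. The excluded points therefore have $\nu$-measure at most
\[
\frac1{25}+\frac1d+\sum_{l\ge0}5^d(r_l/d)^{7d}<1 .
\]

\emph{Choice of $j$.} By \eqref{good1}, the image of $\nu$ under $y\mapsto|x-y|^2$ has a $C^1$ density $p$ with $|p'|\le d^3$. It vanishes outside $(0,4)$. Poisson summation gives
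\[
h\sum_{j=1}^Jp(jh)=\sum_{n\in\mathbb Z}U_{n/h}g(x)\ge\frac12 .
\]
Thus $p(jh)\ge\frac18$ for some $j$, and then $p(v_j)\ge\frac1{10}$.

\emph{The slice.} Let $\mu_\delta$ be $\delta^{-1}$ times the restriction of $\mu$ to $\{y:v_j\le|x-y|^2\le v_j+\delta\}$. For $B\in\mathcal B_l$, Fourier inversion and \eqref{good2} give
\[
\mu_\delta(B)\le\int|U_\omega1_B(x)|\,d\omega\le2\Omega_l\,\mu(B)+(r_l/d)^d .
\]
One ball of $\mathcal B_0$ contains $\B$, so the $\mu_\delta$ have a weak limit point $\mu_*$ as $\delta\to0$. It obeys the same bounds, lives on the required sphere, and has $\int g\,d\mu_*=p(v_j)$. In particular $\Psi(\mu_*)\ge\Psi(\mu)/10$.

A ball $B(y,r)$ that meets $\B$ and has $r_{l+1}<r\le r_l$ lies in some $B\in\mathcal B_l$, and $\mu(B)\le e^3r^s$. Hence $\mu_*(B(y,r))\le d^{b+1}r^{s-b}$ for $r\le1$, and so for all $r$. Take $\mu'=d^{-b-1}\mu_*$.
\end{proof}

To finish, let $\mu_1$ be half of a measure in $\F(s_0)$ supported on $E$, so that $\Psi(\mu_1)\ge\frac12e^{-s_0/2}$. Put $N=kJ$. If $C_0$ is large, then
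\[
\log2+N(b+2)\log d\le Ckd^2a^{-3/2}\log d\le a .
\]
So Lemma \ref{step} can be applied $N$ times in succession, each time to the measure produced by the previous step. We obtain points $x^1,\dots,x^N\in E$ and indices $j_1,\dots,j_N$ with $|x^l-x^{l'}|^2=v_{j_l}$ for $l'>l$. Some index $j$ occurs $k$ times, and the corresponding points have all mutual distances $\sqrt{v_j}>0$.

The numbers $v_j\in[jh,jh+d^{-4}]$ were arbitrary. Hence one of these intervals consists entirely of squared side lengths of regular simplices in $E$ with $k$ vertices. \qed

\section{Proof of Theorem \ref{rhombus}}

\subsection{Preliminary calculations}

Write $d=2n+1$ and fix $s$ with $n+1<s<\hd(E)$. Fix $b>1$ with $b(n+1)<s$, and let $b'$ be the conjugate exponent. Then fix $\kappa>0$ with $\kappa b'<\frac12$ and $n+1+\kappa<s$. Constants in this section depend only on these parameters.

For a pair $p=(x,x')$ of distinct points, put $m_p=\frac{x+x'}{2}$ and $\nu_p=\frac{x-x'}{|x-x'|}$. Let $\ell_p(z)=\nu_p\cdot(z-m_p)$, and let $R_pz=z-2\ell_p(z)\nu_p$ be the reflection exchanging $x$ and $x'$. Suppose that $p$ and a second pair $q=(y,y')$ satisfy
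\begin{equation}\label{three}
\nu_p\cdot\nu_q=0,\qquad\nu_p\cdot(m_p-m_q)=0,\qquad\nu_q\cdot(m_p-m_q)=0 .
\end{equation}
Then each side of $x,y,x',y'$ has squared length $|m_p-m_q|^2+\frac14|x-x'|^2+\frac14|y-y'|^2$, so these points form a rhombus. We obtain the first equation for free by taking $p$ and $q$ in orthogonal $n$-planes.

Let $dA$ be the invariant probability measure on the Grassmannian of $n$-dimensional subspaces of $\R^d$. Let $d(A,A')$ be the invariant probability measure on pairs with $A\perp A'$. For a unit vector $\nu$, let $\gamma_\nu$ be the probability measure on $\{A:\nu\in A\}$ invariant under the orthogonal maps fixing $\nu$. Write $\pi_V$ for the orthogonal projection onto $V$. A standard estimate \cite[Lemma 3.11]{M95}, applied in $\R^d$ and in $\nu^\perp$, gives
\begin{equation}\label{grass}
\int_{\dist(y,A)\le r}dA\le C\Big(\frac r{|y|}\Big)^{n+1},\qquad
\gamma_\nu\{\dist(y,A)\le r\}\le C\Big(\frac r{|\pi_{\nu^\perp}y|}\Big)^{n+1}.
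\end{equation}
For $n=1$ the second bound is trivial.

\begin{definition}
A \emph{pair system} $\lambda$ is a measurable family of finite measures $\lambda_{A,w}$, $w\in A^\perp$, on pairs of distinct points of $(w+A)\cap\B$, such that each $\lambda_A=\int_{A^\perp}\lambda_{A,w}\,dw$ has mass at most $1$.
\end{definition}

Let $\varphi_\delta(u)=\delta^{-1}e^{-\pi u^2/\delta^2}$ and $D(p,q)=\max_{z\in\B}|R_pz-R_qz|$. We define a count of approximate rhombuses and an energy by
\begin{align*}
\Rh^\delta(\lambda)&=\iiint\varphi_\delta\big(\nu_p\cdot(m_p-m_q)\big)\varphi_\delta\big(\nu_q\cdot(m_p-m_q)\big)\,d\lambda_A(p)\,d\lambda_{A'}(q)\,d(A,A'),\\
\E(\lambda)&=\int\!\!\int_{A^\perp}\!\iint D(p,q)^{-\kappa}\,d\lambda_{A,w}(p)\,d\lambda_{A,w}(q)\,dw\,dA .
\end{align*}

\subsection{Upper bound for the high frequencies}

\begin{lemma}\label{high}
For every pair system $\lambda$ and $0<\delta'<\delta\le1$,
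\[
\Rh^{\delta'}(\lambda)\ge\tfrac14\Rh^\delta(\lambda)-C_1\delta^{\kappa/2}\E(\lambda).
\]
\end{lemma}

\begin{proof}
Choose $L\ge3$ so that $e^{-\pi|v|^2}dv$ gives mass at least $\frac12$ to the ball of radius $L-2$ in $\R^{n-1}$. For a pair $p$ in $w+A$, let $\Delta_{p,A}$ be $(n-1)$-dimensional Lebesgue measure on the bisecting disc
\[
\{m_p+v:\ v\in A\cap\nu_p^\perp,\ |v|\le L\}.
\]
For $n=1$ this is the unit mass at $m_p$. Put $F_{A,w}=\int\Delta_{p,A}\,d\lambda_{A,w}(p)$ and $F_A=\int F_{A,w}\,dw$.

\emph{Energy within one plane.} Let $p,q$ be pairs in $w+A$, and put $u=\pi_{\nu_p^\perp}\nu_q$. Then $\ell_q(m_p+v)=\ell_q(m_p)+u\cdot v$ on the disc of $p$. As $0<\kappa<1$,
\[
\iint\frac{d\Delta_{q,A}(z')\,d\Delta_{p,A}(z)}{|z-z'|^{n-1+\kappa}}\le C\int|\ell_q|^{-\kappa}d\Delta_{p,A}\le C\big(|\ell_q(m_p)|+|u|\big)^{-\kappa}.
\]
Reversing $q$ if necessary, we have $|\nu_p-\nu_q|\le2|u|$. Together with the identity $\ell_q(z)-\ell_p(z)=(\nu_q-\nu_p)\cdot(z-m_p)+\ell_q(m_p)$, this gives $D(p,q)\le C(|\ell_q(m_p)|+|u|)$. The Fourier formula for the energy $I_{n-1+\kappa}$ in $\R^n$ now yields
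\begin{equation}\label{fiber}
\int\!\!\int_{A^\perp}\!\int_A|\widehat{F_{A,w}}(\xi)|^2|\xi|^{\kappa-1}d\xi\,dw\,dA\le C\E(\lambda).
\end{equation}

\emph{Averaging over orthogonal planes.} Fix $\xi\in A$. The function $\eta\mapsto\widehat{F_A}(\xi+\eta)$ on $A^\perp$ is the Fourier transform of $w\mapsto\widehat{F_{A,w}}(\xi)$, which is supported in $|w|\le1$. So both its $L^2$ norm and its supremum are at most a constant times the $L^2$ norm of the latter function. Hence
\[
\int_{A^\perp}|\widehat{F_A}(\xi+\eta)|^2(1+|\eta|^{-\kappa})\,d\eta\le C\int_{A^\perp}|\widehat{F_{A,w}}(\xi)|^2dw .
\]
Given $A$, the subspace $A'$ is a uniformly distributed \emph{hyperplane} of $A^\perp$; this is where we use that $d$ is odd. By polar coordinates, the average over $A'$ of $\int_{A'}f(\eta)|\eta|\,d\eta$ equals $c_n\int_{A^\perp}f$. Combining these facts with \eqref{fiber}, we get for $\beta\in\{0,\kappa\}$
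\begin{equation}\label{weighted}
\int\!\!\int_A\!\int_{A'}|\widehat{F_A}(\xi+\eta)|^2|\xi|^{\kappa-1}|\eta|^{1-\beta}d\eta\,d\xi\,d(A,A')\le C\E(\lambda).
\end{equation}
Use \eqref{weighted} once with $\beta=\kappa$, and once with $\beta=0$ and the roles of $(A,\xi)$ and $(A',\eta)$ exchanged. The two weights are $|\xi|^{\kappa-1}|\eta|^{1-\kappa}$ and $|\eta|^{\kappa-1}|\xi|$, with geometric mean $|\xi|^{\kappa/2}$. Cauchy--Schwarz and symmetry therefore give
\begin{equation}\label{key}
\int\!\!\int_{A+A'}|\widehat{F_A}(\zeta)|\,|\widehat{F_{A'}}(\zeta)|\,|\zeta|^{\kappa/2}d\zeta\,d(A,A')\le C\E(\lambda).
\end{equation}

\emph{Comparison with the count.} Put
\[
Q^\delta=\int\!\!\int_{A+A'}\widehat{F_A}(\zeta)\overline{\widehat{F_{A'}}(\zeta)}\,e^{-\pi\delta^2|\zeta|^2}d\zeta\,d(A,A').
\]
By \eqref{key}, $|Q^\delta-Q^{\delta'}|\le C\delta^{\kappa/2}\E(\lambda)$. The inner integral equals
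\[
\iint\delta^{-2n}e^{-\pi|\pi_{A+A'}(z-z')|^2/\delta^2}dF_A(z)\,dF_{A'}(z').
\]
Write $z=m_p+v$ and $z'=m_q+v'$. The Gaussian factors along the orthogonal decomposition
\[
A+A'=\R\nu_p\oplus\R\nu_q\oplus(A\cap\nu_p^\perp)\oplus(A'\cap\nu_q^\perp).
\]
The first two factors form the kernel of $\Rh^\delta$. Since $|m_p-m_q|\le2$, the integrals of the last two factors in $v$ and $v'$ lie in $[\frac12,1]$. Thus $\frac14\Rh^\delta\le Q^\delta\le\Rh^\delta$ for every $\delta\le1$, and the lemma follows.
\end{proof}

\subsection{Pair systems of bounded energy}

\begin{lemma}\label{system}
There is a constant $K$ such that every $\alpha\in\F(s)$ admits a pair system $\lambda$, carried by pairs in $\supp\alpha$ at distance at least $1/K$, with the following properties.
\begin{enumerate}[(a)]
\item $\int|\lambda_A|\,dA\ge\frac34$.
\item $|\lambda_{A,w}|\le K$, and $\int|Ry-y'|^{-\kappa}d\lambda_{A,w}(y,y')\le K$ for every isometry $R$.
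\item There is a measure $\theta$ on $S^{d-1}$ with $\theta(B(\nu,r))\le Kr^{s-1}$ for all $\nu,r$, such that for all Borel $f\ge0$,
\[
\iint f(\nu_p,A)\,d\lambda_A(p)\,dA\le\iint f(\nu,A)\,d\gamma_\nu(A)\,d\theta(\nu).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the sliced measures of \cite[Theorem 9.7 and \S10.1]{M95}. Since $I_{n+1}(\alpha)<\infty$, for almost every $A$ we have $\alpha=\int_{A^\perp}\alpha_{A,w}\,dw$. Here $\alpha_{A,w}$ is the weak limit as $\epsilon\to0$ of the restrictions of $c\,\epsilon^{-n-1}\alpha$ to the $\epsilon$-neighborhood of $w+A$. For Borel $f\ge0$ and $p=(x,x')$, we claim that
\begin{equation}\label{slicing}
\iiint f(p,A)\,d(\alpha_{A,w}\times\alpha_{A,w})(p)\,dw\,dA\le C\iint f(p,A)\,d\gamma_{\nu_p}(A)\,\frac{d(\alpha\times\alpha)(p)}{|x-x'|^{n+1}} .
\end{equation}
It suffices to treat continuous $f$. By Fatou's lemma, the left side is at most
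\[
\liminf_{\epsilon\to0}\ C\epsilon^{-n-1}\int\!\!\int_{\dist(x-x',A)\le2\epsilon}f(p,A)\,dA\,d(\alpha\times\alpha)(p).
\]
By invariance, $dA$ conditioned on $\dist(x-x',A)\le2\epsilon$ tends weakly to $\gamma_{\nu_p}$. So \eqref{slicing} follows from \eqref{grass} and dominated convergence. In particular,
\[
\iint I_\kappa(\alpha_{A,w})\,dw\,dA\le CI_{n+1+\kappa}(\alpha)\le C .
\]

Let $\tau,\tau'>0$. Call $(A,w)$ \emph{good} if $|\alpha_{A,w}|\ge\tau$ and $I_\kappa(\alpha_{A,w})\le1/\tau$. Since $|\alpha_{A,w}|^2\le2I_\kappa(\alpha_{A,w})$, the other $(A,w)$ contribute at most $C\tau+C\sqrt\tau$ to $\iint|\alpha_{A,w}|\,dw\,dA=1$. For good $(A,w)$, let $\lambda_{A,w}$ be the restriction of $|\alpha_{A,w}|^{-1}\alpha_{A,w}\times\alpha_{A,w}$ to $\{|x-x'|\ge\tau'\}$. Otherwise let $\lambda_{A,w}=0$. The restriction removes total mass at most $C\tau^{-1}(\tau')^\kappa$. So (a) holds if we fix $\tau$ and then $\tau'$ small enough.

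For (b), we have $|\lambda_{A,w}|\le\sqrt{2/\tau}$. The Riesz kernel is positive definite, so the mutual energy of $\alpha_{A,w}$ and its image under $R$ is at most $I_\kappa(\alpha_{A,w})$. The integral in (b) is therefore at most $\tau^{-2}$.

For (c), let $\theta$ be the image of $C\tau^{-1}|x-x'|^{-n-1}\alpha\times\alpha$ under $p\mapsto\nu_p$, and use \eqref{slicing}. Fix $x'$ and $r\le2$. The points $x$ with $|x-x'|\approx2^{-j}$ and $\nu_p\in B(\nu,r)$ are covered by $C/r$ balls of radius $2^{-j}r$. Hence
\[
\theta(B(\nu,r))\le C\sum_{j\ge0}2^{j(n+1)}r^{-1}(2^{-j}r)^s\le Cr^{s-1}.\qedhere
\]
\end{proof}

For a piece $\beta$ of radius $r$, we apply Lemma \ref{system} to its normalization, transport the resulting measures $\lambda_A$ back, and multiply them by $|\beta|$. Call the result $\lambda^\beta$. Then $|\lambda^\beta_A|\le|\beta|$, and the inequalities in (a) and (c) hold with a factor $|\beta|$ on the right. Property (b) becomes
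\begin{equation}\label{scaled}
|\lambda^\beta_{A,w}|\le K|\beta|r^{-n-1},\qquad\int|Ry-y'|^{-\kappa}d\lambda^\beta_{A,w}(y,y')\le K|\beta|r^{-n-1-\kappa}.
\end{equation}
The energy of a sum of such systems does not depend on how small the pieces are.

\begin{lemma}\label{uniform}
If $\alpha\in\F(s)$ is a sum of pieces $\beta_i$, then $\E\big(\sum_i\lambda^{\beta_i}\big)\le C_2$.
\end{lemma}

\begin{proof}
Let $B_i$, $r_i$ and $\theta_i$ be the ball, the radius and the measure in (c) attached to $\beta_i$. Let $\E_{ij}$ be the contribution of $p$ from $\lambda^{\beta_i}$ and $q$ from $\lambda^{\beta_j}$. By symmetry we need only consider $r_i\le r_j=:r$.

Fix distinct points $x\in B_i$ and $y\in B_j$. A plane $w+A$ contributes to $\E_{ij}$ only if it meets both balls, and then $\dist(x-y,A)\le4r$. For $p$ in $B_i$ and $q=(y_1,y_2)$ in $B_j\cap\B$,
\[
D(p,q)\ge|R_py_1-y_2|\ge|\ell_p(y_1)+\ell_p(y_2)|\ge2|\nu_p\cdot(x-y)|-8r .
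\]
Integrate in $q$, using the first bound in \eqref{scaled} if $|\nu_p\cdot(x-y)|\ge8r$ and the second otherwise. We obtain
\[
\E_{ij}\le C|\beta_j|r^{-n-1}\int_{\dist(x-y,A)\le4r}\int|\nu_p\cdot(x-y)|^{-\kappa}d\lambda^{\beta_i}_A(p)\,dA .
\]
Where $|\nu_p\cdot(x-y)|\ge\frac12|x-y|$, use $|\lambda_A^{\beta_i}|\le|\beta_i|$ and the first bound in \eqref{grass}. Elsewhere $|\pi_{\nu_p^\perp}(x-y)|\ge\frac12|x-y|$, and we use (c) and the second bound in \eqref{grass}. The result is
\[
\E_{ij}\le\frac{C|\beta_i||\beta_j|}{|x-y|^{n+1}}\Big(|x-y|^{-\kappa}+\int|\nu\cdot(x-y)|^{-\kappa}d\theta_i(\nu)\Big).
\]

Let $\alpha_\nu$ be the image of $\alpha$ under $y\mapsto\nu\cdot y$. For $x\in\B$, Young's inequality and the choice of $b$ and $\kappa$ give
\[
\int\frac{d\alpha(y)}{|x-y|^{n+1}|\nu\cdot(x-y)|^\kappa}\le C+\int\frac{d\alpha(y)}{|\nu\cdot(x-y)|^{\kappa b'}}\le C+C\|\alpha_\nu\|_{L^2(\R)} .
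\]
Average the bound for $\E_{ij}$ in $x$ and $y$ with respect to $\beta_i$ and $\beta_j$, and sum. This gives $\E\le C+C\int\|\alpha_\nu\|_2\,d\theta(\nu)$, where $\theta=\sum|\beta_i|\theta_i$ satisfies $\theta(B(\nu,r))\le Kr^{s-1}$.

The last integral is bounded by Falconer's argument on exceptional projections \cite{Fal82}, which we recall. Since $\alpha$ lives on $\B$, we have $|\widehat\alpha|^2\le C|\widehat\alpha|^2*\psi$ with $\psi(\xi)=(1+|\xi|)^{-d-1}$. Also
\[
\int\!\!\int_\R\psi(\xi-u\nu)\,du\,d\theta(\nu)\le C\int\big(1+\dist(\xi,\R\nu)\big)^{-d}d\theta(\nu)\le C|\xi|^{1-s}.
\]
Therefore
\[
\int\|\alpha_\nu\|_2^2\,d\theta(\nu)=\iint|\widehat\alpha(u\nu)|^2du\,d\theta(\nu)\le C\int|\widehat\alpha(\xi)|^2|\xi|^{1-s}d\xi\le C
\]
by Lemma \ref{energy}, because $s-1>d-s$.
\end{proof}

\subsection{Lower bound}

If the direction of a pair were independent of its position, Cauchy--Schwarz would bound $\Rh^\delta$ from below. An energy increment argument finds a part of $E$ where this independence nearly holds.

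\begin{lemma}\label{lower}
There is an absolute constant $c_0>0$ with the following property. For every $\mu\in\F(s)$ and $\delta\in(0,1]$, there are a piece of $\mu$ with normalization $\alpha$, and a decomposition $\alpha=\sum\beta_i$ into pieces, such that $\Rh^\delta\big(\sum\lambda^{\beta_i}\big)\ge c_0$.
\end{lemma}

\begin{proof}
Let $\eta>0$ and $N\in\mathbb N$. Partition $S^{d-1}$ into $J=J(\eta)$ Borel cells of diameter at most $\eta$. Use Lemma \ref{pieces} to build a tree of depth $N$ with root $\mu$, in which every piece of radius $r$ is the sum of its children, of radii at most $\eta r$.

For a node $\alpha$, let $\Lambda^\alpha$ be the sum of $\lambda^\beta$ over the leaves $\beta$ below $\alpha$. Let $\omega_A^\alpha$ be the image of $\Lambda_A^\alpha/|\alpha|$ under $p\mapsto\nu_p$. Let $v^\alpha(A)\in\R^J$ list the masses that $\omega_A^\alpha$ gives to the cells. In the Hilbert space $L^2(dA;\R^J)$ we have $\|v^\alpha\|\le1$ and $|\alpha|v^\alpha=\sum_{\alpha'}|\alpha'|v^{\alpha'}$, where $\alpha'$ runs over the children of $\alpha$. Summing over the nodes $\alpha$ that are not leaves, and telescoping,
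\[
\sum_\alpha\sum_{\alpha'}|\alpha'|\,\|v^{\alpha'}-v^\alpha\|^2=\sum_{\text{leaves }\beta}|\beta|\,\|v^\beta\|^2-\|v^\mu\|^2\le1 .
\]
The masses of these nodes add up to $N$. So some $\alpha$ has $\sum_{\alpha'}|\alpha'|\,\|v^{\alpha'}-v^\alpha\|^2\le|\alpha|/N$. Normalize this $\alpha$, together with its descendants, and write $\lambda=\Lambda^\alpha$ and $\omega_A=\omega_A^\alpha$.

Let $f$ be a $1$-Lipschitz function on $\B\times S^{d-1}$ with $|f|\le1$. Replacing $f$ by a constant on each product of a child and a cell gives
\[
\Big|\int f(m_p,\nu_p)\,d\lambda_A(p)-\iint f\,d\alpha\,d\omega_A\Big|\le C\eta+\sqrt J\sum_{\alpha'}|\alpha'|\,|v^{\alpha'}(A)-v^\alpha(A)| .
\]
The $dA$-integral of the right side is at most $C\eta+\sqrt{J/N}$. The kernel of $\Rh^\delta$ is bounded and Lipschitz in $(m_p,\nu_p)$ and in $(m_q,\nu_q)$, with constants depending on $\delta$. Applying the estimate to each of these variables in turn, we get
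\[
\Rh^\delta(\lambda)\ge\iiint G(\nu,\nu')\,d\omega_A(\nu)\,d\omega_{A'}(\nu')\,d(A,A')-C_\delta\big(\eta+\sqrt{J/N}\big),
\]
where
\[
G(\nu,\nu')=\iint\varphi_\delta(\nu\cdot(x-y))\,\varphi_\delta(\nu'\cdot(x-y))\,d\alpha(x)\,d\alpha(y).
\]

The map $x\mapsto(\nu\cdot x,\nu'\cdot x)$ sends $\B$ into at most $9\delta^{-2}$ disjoint squares of side $\delta$. By Cauchy--Schwarz, $x$ and $y$ land in the same square with probability at least $\delta^2/9$. Hence $G\ge e^{-2\pi}/9$. Since $|\omega_A|\le1$, property (a) gives
\[
\int|\omega_A||\omega_{A'}|\,d(A,A')\ge\int\big(|\omega_A|+|\omega_{A'}|-1\big)\,d(A,A')\ge\frac12 .
\]
Taking $\eta$ small and then $N$ large proves the lemma with $c_0=e^{-2\pi}/20$.
\end{proof}

\subsection{Conclusion of the proof}

Choose $\delta\in(0,1]$ with $C_1C_2\delta^{\kappa/2}\le c_0/16$. Apply Lemma \ref{lower} to a measure in $\F(s)$ supported on $E$. After a similarity, $\alpha$ is supported on $E$. By monotone convergence, some finite sum $\lambda$ of the systems $\lambda^{\beta_i}$ has $\Rh^\delta(\lambda)\ge c_0/2$. Lemma \ref{uniform} gives $\E(\lambda)\le C_2$, so Lemma \ref{high} gives
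\[
\Rh^{\delta'}(\lambda)\ge c_0/16\quad\text{for all }\delta'<\delta .
\]
Because the sum is finite, $\lambda$ is carried by a compact set $X=\{(x,x')\in E^2:|x-x'|\ge r_0\}$ with $r_0>0$. Suppose that \eqref{three} has no solution in $X^2$. Then
\[
|\nu_p\cdot(m_p-m_q)|+|\nu_q\cdot(m_p-m_q)|
\]
has a positive minimum on $\{(p,q)\in X^2:\nu_p\perp\nu_q\}$. This forces $\Rh^{\delta'}(\lambda)\to0$ as $\delta'\to0$, a contradiction. \qed

\section{Concluding remarks}

The natural goal for even necklaces is to match what is known for chains: an interval of gaps whenever $\hd(E)>\frac{d+1}{2}$, for all even $k$ with $(d,k)\ne(2,4)$. Any lower threshold would improve the Mattila--Sj\"olin theorem. We have not proved this statement. Theorem \ref{necklace}\,(i) misses it by $\frac1{k-2}$. Theorem \ref{rhombus} reaches the exponent, but only for $k=4$ and odd $d$, and it gives no interval of side lengths.

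The restriction to odd $d$ comes from \eqref{weighted}, where one spare dimension supplies the weight $|\eta|$. If $d$ is even, orthogonal planes of dimension $\frac d2$ leave no spare dimension, while a typical plane of dimension $\frac d2-1$ misses a set of dimension near $\frac{d+1}{2}$.

For odd $k$, Lemmas \ref{schatten} and \ref{nondegenerate} hold in the whole range \eqref{range}. Only the positivity of $\tr T_t^k$ for some $t$ is missing there. Our substitute in part (ii) is not effective, and part (iii) has content only in high dimensions.

\end{document}
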